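\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Generators and relations for lattices with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

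\begin{abstract}
Cartwright and Steger gave a test which certifies that a finite set $S$ of isometries contains every element of $\langle S\rangle$ moving a base point by at most $r_1$, and which yields a presentation. It requires $r_1$ to exceed twice the radius of the region cut out by the bisectors of $S$, so it cannot apply to a lattice with cusps. We replace this threshold by one which is never larger and is always finite.

We prove that the new test succeeds for every lattice acting on a symmetric space of noncompact type with its Killing metric, and for every base point. The reason is that the Dirichlet domains of all these lattices are finite-sided. We also determine exactly which other invariant Riemannian metrics have this property.

An example shows that the corresponding statement for Selberg's polyhedral variant of the Dirichlet domain is false in $SL(n,\R)$ for each $n\ge3$.
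\end{abstract}
\maketitle

\section{Introduction}
Suppose that $\Gamma$ acts isometrically on a simply connected geodesic space $X$, and that a computation has produced a finite set $S$ of generators, each moving a point $o$ by at most $r_1$. One would like to know that $\Gamma$ has no further elements of this kind. Let $r_0$ be the radius of the set of points which are at least as close to $o$ as to every point of $S.o$. Cartwright and Steger \cite[Theorem~2.1]{CS} proved that nothing is missing if $r_1>2r_0$ and no product of two elements of $S$ is missing. They used this in the enumeration of the fake projective planes. When $\Gamma\backslash X$ is unbounded, $r_0$ is infinite and their theorem gives no information.

The other standard tool is Poincar\'e's polyhedron theorem. In real hyperbolic space it leads to an algorithm \cite{Riley,EP}, which terminates for lattices because their Dirichlet domains are finite-sided \cite{Ratcliffe}. For $SL(n,\R)$, Kapovich \cite{Kapovich} proposed a version using Selberg's polyhedral domain. Du \cite{Du} proved the completeness condition which this requires, for domains of finite volume when $n=3$. Whether Selberg's domain is finite-sided for non-cocompact lattices is recorded as open in \cite[\S2.1]{Du}, following \cite{Kapovich}. Davalo and Riestenberg \cite{DR} obtained finite-sided domains for certain Anosov subgroups, using Finsler metrics. We know of no earlier finiteness theorem for the Riemannian Dirichlet domains of irreducible non-cocompact lattices of higher rank.

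In Section~2 we replace $2r_0$ by a number $r_*\le2r_0$ which is always finite and is again determined by $S$ and its pairwise products. The resulting theorem contains that of \cite{CS}, and its proof develops their method of labelling a subdivided disc by group elements. No conditions at the cusps have to be checked. For a discrete group of isometries of a Hadamard manifold, the test succeeds for large $r_1$ if and only if the Dirichlet domain meets only finitely many of its translates.

In Section~3 we show that this holds for \emph{every} lattice in a symmetric space of noncompact type, of any rank, provided that the metric comes from the Killing form. More generally it holds when the metric is proportional to the Killing metric on each factor which carries a non-cocompact irreducible factor of the lattice. The proof gives no explicit bound for $r_1$. In Section~4 we show that for all other invariant Riemannian metrics every Dirichlet domain of the lattice has infinitely many sides.

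In Section~5 we answer the question about Selberg's domain in the negative. The lattices exhibited there pass our test, whereas the algorithm based on Selberg's domain cannot terminate for them.

\section{General results}\label{sec:general}
In this section $\Gamma$ acts by isometries, not necessarily faithfully or properly, on a simply connected geodesic metric space $X$ with base point $o$. Write $|g|=d(o,g.o)$, and for $A\subset\Gamma$ put
\[
\cF_A=\{x\in X:d(x,o)\le d(x,g.o)\ \text{for all}\ g\in A\}.
\]
The Dirichlet domain is $\cF=\cF_\Gamma$, and its set of neighbours is
\[
\cN=\{g\in\Gamma:\cF\cap g.\cF\ne\emptyset\}.
\]

Let $S$ be a finite symmetric generating set containing $1$, let $S^2=\{gg':g,g'\in S\}$, and let $r_0=\sup\{d(x,o):x\in\cF_S\}\le\infty$. We say that $g$ \emph{reaches} $\cF_S$ if there is a bounded sequence $x_j\in\cF_S$ with
\[
\limsup_j\bigl(d(x_j,g.o)-d(x_j,o)\bigr)\le0.
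\]
If $X$ is proper, this just means that $d(x,g.o)\le d(x,o)$ for some $x\in\cF_S$. Put
\[
r_*=\max\{|g|:g\in S^2\ \text{and $g$ reaches}\ \cF_S\}.
\]
This is finite, and $r_*\le2r_0$ by the triangle inequality.

We say that $X$ has \emph{Lipschitz fillings} if each Lipschitz map from the boundary of a square to $X$ has a Lipschitz extension to the square. Coning along geodesics shows that CAT(0) spaces have this property.

\begin{theorem}\label{thm:main}
Assume that $\cF_S$ is bounded or that $X$ has Lipschitz fillings. Let $r_1\ge r_*$, and assume that
\begin{itemize}
\item[(a)] $|g|\le r_1$ for all $g\in S$,
\item[(b)] every $g\in S^2$ with $|g|\le r_1$ belongs to $S$.
\end{itemize}
Then $S=\{g\in\Gamma:|g|\le r_1\}$. Moreover $\cF_S=\cF$ and $\cN\subset S$.
\end{theorem}

The case $r_1>2r_0$ is \cite[Theorem~2.1]{CS}. We do not know whether the assumption on fillings can be dropped when $\cF_S$ is unbounded. The proof takes four lemmas, of which the first does not use the hypotheses of the theorem.

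\begin{lemma}\label{lem:star}
Let $A\subset\Gamma$, with $\{g\in A:|g|\le r\}$ finite for each $r$. If $x\in\cF_A$, then every geodesic from $o$ to $x$ lies in $\cF_A$. If $x\notin\cF_A$, there are $h\in A$ and $y\in\cF_A$ such that $d(y,h.o)=d(y,o)$ and $d(x,h.o)<d(x,o)$.
\end{lemma}
\begin{proof}
Along a geodesic from $o$ to $x$, each function $y\mapsto d(y,g.o)-d(y,o)$ starts at $|g|\ge0$ and is non-increasing. This gives the first assertion. If the function is negative at $x$ then $|g|\le2d(x,o)$, so this happens for only finitely many $g\in A$. For the second assertion, let $y$ be the first point at which one of these finitely many functions vanishes.
\end{proof}

Now assume the hypotheses of Theorem~\ref{thm:main}. By (b), no element of the finite set $S^2\setminus S$ reaches $\cF_S$. So for each $R$ there is an $\epsilon_R>0$ such that
\begin{equation}\label{eq:gap}
d(x,g.o)\ge d(x,o)+3\epsilon_R\quad\text{if}\ g\in S^2\setminus S,\ x\in\cF_S\ \text{and}\ d(x,o)\le R.
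\end{equation}
Call $g$ a \emph{label} of $x$ if $x\in g.\cF_S$, that is, if $d(x,g.o)\le d(x,gs.o)$ for all $s\in S$. The \emph{height} of this label is $d(x,g.o)$. Write $g\sim g'$ if $g^{-1}g'\in S$.

\begin{lemma}\label{lem:labels}
Let $g$ be a label of $x$ of height at most $R$.
\begin{itemize}
\item[(i)] If $g'\sim g$ is a label of $x'$, the two heights differ by at most $d(x,x')$.
\item[(ii)] If $d(x,x')<\epsilon_R$, then any $g'\in gS$ which minimizes $d(x',g'.o)$ over $gS$ is a label of $x'$.
\item[(iii)] Let $g',g''$ be labels of $x',x''$, where $\{x,x',x''\}$ has diameter less than $\epsilon_R$. If $g\sim g'\sim g''$, then $g\sim g''$.
\end{itemize}
\end{lemma}
\begin{proof}
We may take $g=1$. For (i), $d(x',g'.o)\le d(x',o)\le d(x,o)+d(x,x')$, and the roles of the two labels can be exchanged.

For (ii), if $h\in S^2\setminus S$ then \eqref{eq:gap} gives $d(x',h.o)>d(x,o)+2\epsilon_R>d(x',o)$. So $g'$ minimizes the distance over all of $S^2$, which contains $g'S$.

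For (iii), we have $g''\in S^2$, and two applications of (i) give
\[
d(x,g''.o)\le d(x,x'')+d(x'',g''.o)<d(x,o)+3\epsilon_R.
\]
Hence $g''\in S$ by \eqref{eq:gap}.
\end{proof}

\begin{lemma}\label{lem:generate}
The set $S_0=\{s\in S:\cF_S\cap s.\cF_S\ne\emptyset\}$ generates $\Gamma$.
\end{lemma}
\begin{proof}
We argue as in \cite[Lemma~2.1]{CS}. If the lemma fails, take $g\in S\setminus\langle S_0\rangle$ with $|g|$ least. If $|g|=0$, then $g$ is a label of $o$ by Lemma~\ref{lem:labels}(ii), and so $g\in S_0$. Thus $|g|>0$ and $g.o\notin\cF_S$. Take $h\in S$ and $y$ as in Lemma~\ref{lem:star}, for $x=g.o$. By Lemma~\ref{lem:labels}(ii), $h$ is a label of $y$, so $h\in S_0$. Also $|h^{-1}g|<|g|$, so $h^{-1}g\in S$ by (b). By minimality $h^{-1}g\in\langle S_0\rangle$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:disc}
If $\cF_S\cap g.\cF_S\ne\emptyset$, then $g\in S$.
\end{lemma}
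\begin{proof}
Let $x$ lie in the intersection. Write $g=s_1\cdots s_n$ with all $s_k$ in the symmetric set $S_0$, and put $g_k=s_1\cdots s_k$, with $g_0=1$. Consecutive sets $g_k.\cF_S$ meet. So by Lemma~\ref{lem:star} there is a Lipschitz, piecewise geodesic loop $c:[0,1]\to X$ based at $x$ which maps $[\frac k{n+1},\frac{k+1}{n+1}]$ into $g_k.\cF_S$ for $k=0,\ldots,n$. Let $R_0$ bound the height of $g_k$ along this part of $c$, for every $k$.

Choose a continuous $\varphi:[0,1]^2\to X$ which equals $c$ on the bottom side and $x$ on the other three sides. If $\cF_S$ is bounded, put $R=r_0$. Otherwise choose $\varphi$ to be $L$-Lipschitz for some $L$, and put $R=R_0+L$. Divide the square into $m^2$ equal squares, where $m$ is a multiple of $n+1$ so large that the image of each has diameter less than $\epsilon_R$.

We choose a label $g_{i,j}$ for each point $\varphi(i/m,j/m)$. On the bottom row we use the $g_k$ in order, so that
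\[
1=g_{0,0}\sim g_{1,0}\sim\cdots\sim g_{m,0}=g.
\]
Then we move up each column, using Lemma~\ref{lem:labels}(ii) to choose $g_{i,j+1}\sim g_{i,j}$. The heights never exceed $R$. This is clear if $R=r_0$, and in the other case Lemma~\ref{lem:labels}(i) bounds the height of $g_{i,j}$ by $R_0+Lj/m$.

If $g_{i,j}\sim g_{i+1,j}$, then Lemma~\ref{lem:labels}(iii) gives first $g_{i,j+1}\sim g_{i+1,j}$ and then $g_{i,j+1}\sim g_{i+1,j+1}$. So consecutive labels in the top row are related by $\sim$. Going up the left side, along the top and down the right side, we get a chain $1\sim\cdots\sim g$ of labels of the single point $x$. By Lemma~\ref{lem:labels}(iii) again, $1\sim g$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:main}]
Let $g\in\Gamma$ and $x\in\cF_S$, and put $R=d(x,g.o)$. Divide a geodesic from $g.o$ to $x$ by points $g.o=x_0,\ldots,x_n=x$ into pieces shorter than $\epsilon_R$. By Lemma~\ref{lem:labels}(i) and (ii), these points have labels $g=g_0\sim g_1\sim\cdots\sim g_n$ with $d(x_i,g_i.o)\le d(x_i,g.o)$. Hence
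\begin{equation}\label{eq:descent}
d(x,g_i.o)\le d(x,g.o)\quad\text{for all}\ i.
\end{equation}
By Lemma~\ref{lem:disc}, $g_n\in S$, and so $d(x,o)\le d(x,g_n.o)\le d(x,g.o)$. This proves that $\cF_S=\cF$, and then Lemma~\ref{lem:disc} says that $\cN\subset S$.

Finally, take $x=o$ and $|g|\le r_1$. Then $|g_i|\le r_1$ for all $i$, by \eqref{eq:descent}. Since $g_n\in S$ and $g_i\in g_{i+1}S$, downward induction using (b) gives $g\in S$.
\end{proof}

Because faithfulness was not assumed, a presentation follows quickly.

\begin{theorem}\label{thm:presentation}
Under the hypotheses of Theorem~\ref{thm:main}, $\Gamma$ is presented by the generators $S_*=\{g\in S:|g|\le r_*\}$ and the relations $g_1g_2=g_3$ which hold among them.
\end{theorem}
\begin{proof}
The set $S_*$ contains $S_0$, so it generates $\Gamma$, and $\cF_{S_*}=\cF_S$ by Lemma~\ref{lem:star}. So $S_*$ satisfies the hypotheses of Theorem~\ref{thm:main} with $r_1=r_*$. Let $\tilde\Gamma$ be the group with the stated presentation, acting on $X$ through $\Gamma$. Its set $\tilde S_*$ of generators is symmetric, contains $1$, and satisfies the same hypotheses, with (b) following from the relations. By Theorem~\ref{thm:main}, the kernel of $\tilde\Gamma\to\Gamma$ lies in $\tilde S_*$. But $\tilde S_*$ maps injectively to $\Gamma$.
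\end{proof}

Theorem~\ref{thm:main} has the following converse.

\begin{proposition}\label{prop:converse}
Suppose that $X$ is proper, that $\{g\in\Gamma:|g|\le r\}$ is finite for each $r$, and that $\cN$ is finite. Then any finite symmetric set $S\supset\cN$ generates $\Gamma$ and satisfies $\cF_S=\cF$ and $r_*=\max\{|g|:g\in\cN\}$.
\end{proposition}
\begin{proof}
An element $h$ is in $\cN$ if and only if $d(y,h.o)\le d(y,o)$ for some $y\in\cF$. So Lemma~\ref{lem:star}, with $A=\Gamma$, gives $\cF_\cN=\cF$. Hence $\cF_S=\cF$, and the elements which reach $\cF_S$ are those of $\cN$. If $|g|=0$ then $g\in\cN$. If $|g|>0$ then $g.o\notin\cF_\cN$, so $|h^{-1}g|<|g|$ for some $h\in\cN$. By induction, $\cN$ generates $\Gamma$.
\end{proof}

\begin{example}
Let $\Gamma=PSL(2,\Z)$ act on the upper half plane, with $o=i$. Let $K$ be generated by $z\mapsto-1/z$, let $t(z)=z+1$, and let $S=K\cup Kt^{\pm1}K$. Then
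\[
\cF_S=\{z:|\mathrm{Re}\,z|\le1/2,\ |z\pm1|\ge1\},
\]
and $r_0=\infty$. Up to the action of $K$, the points $g.o$ with $g\in S^2\setminus S$ are $i\pm2$ and $(i\pm3)/2$. The regions at least as close to them as to $i$ are $\pm\mathrm{Re}\,z\ge1$ and $|z\mp3|\le\sqrt5$, and these miss $\cF_S$. So Theorem~\ref{thm:main} applies with $r_1=r_*=\cosh^{-1}(3/2)$.
\end{example}

\begin{example}
The condition $r_1\ge r_*$ cannot be weakened to $r_1\ge\theta r_*$, or even to $r_1\ge2\theta r_0$, for any fixed $\theta<1$. Let $X=\R^3$, with $o$ the origin. Let $t$ be the screw motion which translates by $1$ along the vertical axis and rotates about it by an irrational multiple of $\pi$. Let $S$ consist of $t^{\pm1}$ and the horizontal translations $v\in m^{-1}\Z^2$ of length at most $1$. Since $|vt^{\pm1}|^2=|t^{\pm1}v|^2=1+|v|^2$, conditions (a) and (b) hold with $r_1=1$. Also $r_*\le2r_0=(1+2/m^2)^{1/2}$. But if $|v|=1/m$, then $tvt^{-1}$ is a translation of length $1/m$ which is not in $S$.
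\end{example}

\section{Lattices in symmetric spaces}\label{sec:lattices}
Let $X=X_1\times\cdots\times X_l$ be a Riemannian symmetric space of noncompact type, with the $X_i$ irreducible. Let $G=G_1\times\cdots\times G_l$ be the identity component of its isometry group. Let $B=\sum B_i$ be the Killing form of the real Lie algebra $\fg=\bigoplus\fg_i$ of $G$. For $x\in X$, let $\theta_x$ be the Cartan involution and $\fp_x$ its $(-1)$-eigenspace, which we identify with the tangent space at $x$. The metric is then $\sum c_iB_i$ for some constants $c_i>0$. The \emph{Killing metric} is the one with all $c_i=1$.

Let $\Gamma$ be a lattice in the isometry group of $X$. The indices $1,\ldots,l$ fall into blocks $I$ such that $\Gamma_I=\Gamma\cap\prod_{i\in I}G_i$ is an irreducible lattice acting on $X_I=\prod_{i\in I}X_i$, and $\prod_I\Gamma_I$ has finite index in $\Gamma$ \cite[\S4.3]{Morris}. We call the metric \emph{balanced} for $\Gamma$ if $c_i$ is constant on each block $I$ for which $\Gamma_I$ is not cocompact. The Killing metric is always balanced, as is every invariant metric when $X$ is irreducible.

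\begin{theorem}\label{thm:lattices}
Let $\Gamma$ be a lattice in the isometry group of $X$.
\begin{itemize}
\item[(i)] If the metric is balanced, then $\cN$ is finite for every base point $o$. Moreover, $\max\{|g|:g\in\cN\}$ is bounded as $o$ varies in a compact set.
\item[(ii)] If the metric is not balanced, then $\cF_S\ne\cF$ for every base point and every finite $S\subset\Gamma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:terminate}
Let $A$ be a finite symmetric generating set of a lattice $\Gamma$, and let $S(r_1)$ be the smallest set which contains $A\cup\{1\}$ and satisfies \textup{(b)}. If the metric is balanced, then $S(r_1)$ satisfies the hypotheses of Theorem~\ref{thm:main} for all large $r_1$. If it is not balanced, no generating set of $\Gamma$ satisfies them.
\end{corollary}
\begin{proof}
In the balanced case, write each element of $\cN$ as a word in $A$. Suppose that $r_1\ge|g|$ for all $g\in A$ and for all initial segments $g$ of these words. Then $S(r_1)$ is finite and symmetric, satisfies (a), and contains $\cN$. So $r_1\ge r_*$ by Proposition~\ref{prop:converse}. The last assertion follows from (ii) and Theorem~\ref{thm:main}.
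\end{proof}

We prove (i) now and (ii) in the next section. Both proofs use the arithmeticity theorems of Margulis \cite{Margulis}, Corlette \cite{Corlette} and Gromov--Schoen \cite{GS}, in the following form (see \cite[Chapter~5]{Morris}).

\begin{itemize}
\item[(A)] Suppose that $\Gamma_I$ is not cocompact and that $X_I$ is not a real or complex hyperbolic space. Then there are a number field $k$, with archimedean completions $k_i$ indexed by $i\in I$, and an absolutely simple Lie algebra $\fh$ over $k$, such that $\fg_i=\fh\otimes_kk_i$ and $\Gamma_I$ is commensurable with the stabilizer of a $\Z$-lattice in $\fh$. The algebra $\fh$ has a proper parabolic $k$-subalgebra.
\end{itemize}

Say that $p$ is \emph{nearest} to $y$ if $d(y,p)\le d(y,\gamma.p)$ for all $\gamma\in\Gamma$. We shall establish the following property.

\begin{itemize}
\item[(P)] There is a set $\Omega\subset X$ with $\Gamma.\Omega=X$ such that, for each compact $\cK\subset X$, the points of $\Gamma.\cK$ which are nearest to some point of $\Omega$ form a bounded set.
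\end{itemize}

We begin with an irreducible lattice as in (A), and the Killing metric. Thus $\fh$ is a $\Q$-form of $\fg$, and $G=\mathbf G(\R)^\circ$ for an adjoint $\Q$-group $\mathbf G$. Put $m=\dim\fg$. Each $x\in X$ gives a positive definite form $Q_x(v)=-B(v,\theta_xv)$ on $\fg$, and hence forms on the exterior powers $\bigwedge^\nu\fg$, which we also call $Q_x$. They satisfy $Q_{g.x}(v)=Q_x(g^{-1}v)$. Let
\[
\tau_\nu(y)=\sum_w w\otimes w,\qquad e_\nu(x,y)=\langle Q_x,\tau_\nu(y)\rangle=\sum_wQ_x(w),
\]
where $w$ runs over a $Q_y$-orthonormal basis of $\bigwedge^\nu\fg$. Then $\tau_\nu(g.y)=g\tau_\nu(y)$.

Each $e_\nu(x,y)$ is linear in $\tau_\nu(y)$, and the next lemma shows that together they control the distance. It is a case of the ``sum of squared logarithms inequality'' of Borisov, Neff, Sra and Thiel \cite{BNST}; see also \cite{Sra}. We include a proof, since we need strict inequality.

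\begin{lemma}\label{lem:monotone}
If $e_\nu(x,y)\le e_\nu(x',y)$ for $\nu=1,\ldots,m$, and at least one of these inequalities is strict, then $d(x,y)<d(x',y)$.
\end{lemma}
\begin{proof}
Write $x=\exp(H).y$ with $H\in\fp_y$. The operator $\ad H$ is self-adjoint for $Q_y$. Its eigenvalues $\mu_1,\ldots,\mu_m$ are symmetric about $0$, because $\theta_yH=-H$. We have $d(x,y)^2=B(H,H)=\sum\mu_i^2$. An orthonormal basis of eigenvectors shows that $e_\nu(x,y)$ is the $\nu$-th elementary symmetric function of the numbers $e^{-2\mu_i}$. Now
\[
t^2=\int_0^\infty\log\frac{(1+se^t)(1+se^{-t})}{(1+s)^2}\,\frac{ds}s\qquad(t\in\R),
\]
since the right side vanishes at $t=0$ and has derivative
$\bigl[\log\frac{1+se^t}{1+se^{-t}}\bigr]_{s=0}^{\infty}=2t$. Summing over $t=2\mu_i$ gives
\[
d(x,y)^2=\frac12\int_0^\infty\log\frac{1+\sum_{\nu=1}^me_\nu(x,y)s^\nu}{(1+s)^m}\,\frac{ds}s,
\]
and the lemma follows.
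\end{proof}

Let $\mathbf P$ be a minimal parabolic $\Q$-subgroup of $\mathbf G$, and $\mathbf T\subset\mathbf P$ a maximal $\Q$-split torus. Choose $x_0$ so that $\fp_{x_0}$ contains the Lie algebra of $\mathbf T(\R)$. Let $A^+$ be the set of $a\in\mathbf T(\R)^\circ$ such that $\alpha(a)\ge1$ for all roots $\alpha$ of $\mathbf T$ in $\mathbf P$. Reduction theory (\cite[\S13]{Borel}, \cite[Chapter~19]{Morris}) provides, for any arithmetic subgroup $\Gamma$ of $\mathbf G(\Q)$, a finite set $\Xi\subset\mathbf G(\Q)$ and a compact set $\omega\subset\mathbf P(\R)$ such that
\begin{equation}\label{eq:siegel}
X=\Gamma.\Omega\quad\text{for}\quad\Omega=\Xi\,\omega A^+.x_0.
\end{equation}
(The usual statement involves a translate $a_0A^+$. We have absorbed $a_0$ into $\omega$.) The next lemma is a variant of the classical comparison between Siegel sets and rational polyhedral cones \cite[Chapter~II]{AMRT}.

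\begin{lemma}\label{lem:cone}
For each $\nu$ there is a finite set $\Sigma_\nu$ of rational vectors in $\bigwedge^\nu\fg$ such that every $\tau_\nu(y)$, $y\in\Omega$, is a non-negative combination of the $v\otimes v$, $v\in\Sigma_\nu$.
\end{lemma}
\begin{proof}
As $\Xi$ is finite and preserves rationality, it suffices to treat $y=pa.x_0$ with $p\in\omega$ and $a\in A^+$. The weight spaces $W_\chi$ of $\mathbf T$ in $\bigwedge^\nu\fg$ are rational, and are mutually orthogonal for $Q_{x_0}$. For a subspace $U$, let $\tau_U$ be the sum of the $w\otimes w$ over a $Q_{x_0}$-orthonormal basis of $U$. Then
\[
\tau_\nu(y)=\sum_\chi\chi(a)^2\,p\tau_{W_\chi}=\int_0^\infty p\tau_{U(t)}\,dt,
\quad\text{where}\quad U(t)=\bigoplus_{\chi(a)^2\ge t}W_\chi.
\]
Each $U(t)$ is rational. It is invariant under $\mathbf P(\R)$, because the centralizer of $\mathbf T$ preserves each $W_\chi$, and multiplying $\chi$ by a positive root does not decrease $\chi(a)$. Only finitely many subspaces $U$ arise as $a$ and $t$ vary. For each nonzero one, $\{p\tau_U:p\in\omega\}$ is a compact set of positive definite symmetric tensors on $U$. It is therefore covered by finitely many simplices with rational positive definite vertices. By diagonalization over $\Q$, each vertex is a positive combination of tensors $v\otimes v$ with $v$ rational. Let $\Sigma_\nu$ consist of all these $v$.
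\end{proof}

\begin{proposition}\label{prop:arithmetic}
An arithmetic subgroup $\Gamma\subset G\cap\mathbf G(\Q)$ has property~\textup{(P)} for the Killing metric.
\end{proposition}
\begin{proof}
Take $\Omega$ as in \eqref{eq:siegel}. If (P) fails, there are distinct $\gamma_j\in\Gamma$, points $o_j$ in a compact set, and $y_j\in\Omega$, such that $\gamma_j.o_j$ is nearest to $y_j$. By Lemma~\ref{lem:cone}, after passing to a subsequence we can write
\[
\tau_\nu(y_j)=\sum_{v\in J_\nu}c_{j,v}\,v\otimes v\quad\text{with all}\ c_{j,v}>0,
\]
where the sets $J_\nu\subset\Sigma_\nu$ do not depend on $j$. Thus, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq:linear}
e_\nu(\gamma.o_j,y_j)=\sum_{v\in J_\nu}c_{j,v}\,Q_{o_j}(\gamma^{-1}v).
\end{equation}
The $\Gamma$-orbit of a rational vector lies in a $\Z$-lattice. So after passing to a further subsequence and renumbering, for each $v\in\bigcup J_\nu$ the sequence $\gamma_j^{-1}v$ is either constant or tends to infinity. Since $\tau_1(y_j)$ is nondegenerate, $J_1$ spans $\fg$. As the $\gamma_j$ are distinct, the second alternative holds for some $v\in J_1$.

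Hence for large $j$ we have $Q_{o_j}(\gamma_1^{-1}v)\le Q_{o_j}(\gamma_j^{-1}v)$ for all $v\in\bigcup J_\nu$, with at least one strict inequality. By \eqref{eq:linear} and Lemma~\ref{lem:monotone}, $d(\gamma_1.o_j,y_j)<d(\gamma_j.o_j,y_j)$. This contradicts the choice of $\gamma_j$.
\end{proof}

We treat the remaining irreducible lattices directly. In the real case, finiteness of the Dirichlet domain is classical \cite{Ratcliffe}.

\begin{proposition}\label{prop:rankone}
A non-cocompact lattice $\Gamma$ acting on a real or complex hyperbolic space has property~\textup{(P)}.
\end{proposition}
\begin{proof}
By Garland and Raghunathan \cite{GR}, $X=\Gamma.\Omega$, where $\Omega$ is a finite union of sets $\omega\times[u_0,\infty)$. Each of these is written in its own horospherical coordinates $X=N\times\R_{>0}$, with $\omega\subset N$ compact, $u_0>0$, and $\Lambda=\Gamma\cap N$ cocompact in $N$. It suffices to consider one such set. Write the elements of $N$ as pairs $(z,v)$. In the complex case $v\in\R$ is the coordinate on the centre of the Heisenberg group $N$, and in the real case $v=0$. After scaling the metric, the standard distance formula reads
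\begin{equation}\label{eq:horo}
\cosh^2d\bigl((n,u),(n',u')\bigr)=\frac{(|z|^2+u+u')^2+v^2}{4uu'},\qquad(z,v)=n^{-1}n'.
\end{equation}
Recall also that $\Lambda$ meets the centre of $N$ in a cocompact subgroup.

Let $p=(n',u')\in\Gamma.\cK$ be nearest to $y=(n,u)\in\omega\times[u_0,\infty)$. The orbit of $p$ meets $\cK$, so $u/(4u')\le\cosh^2d(y,p)\le Cu$ for a constant $C$. Thus $u'$ is bounded away from $0$. Next, let $\lambda\ne1$ be an element of $\Lambda$ central in $N$. No conjugate of $\lambda$ fixes a point of $X$, and only finitely many elements of $\Gamma$ move some point of $\cK$ by at most $1$. So the displacement of $\lambda$ is bounded away from $0$ on $\Gamma.\cK$. By \eqref{eq:horo}, this bounds $u'$ from above.

Some point of $\Lambda.p$ has its $N$-coordinate in a fixed compact set, and so gives a bounded pair $(z_1,v_1)$ in \eqref{eq:horo}. As $p$ is nearest,
\[
(|z|^2+u+u')^2\le(|z_1|^2+u+u')^2+v_1^2\le(|z_1|^2+|v_1|+u+u')^2.
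\]
So $z$ is bounded. In the complex case, central elements of $\Lambda$ translate $v$ and do not change $z$, so $v$ is bounded too. Hence $p$ lies in a bounded set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}(i)]
A cocompact lattice has (P) for any metric, with $\Omega$ compact. Property (P) is unaffected by scaling the metric, and it passes to direct products, since a point is nearest in a product exactly when each coordinate is. It also passes from a subgroup $\Gamma'$ of finite index to $\Gamma$. Indeed $\Gamma.\cK=\Gamma'.\cK'$ for a compact $\cK'$, and a point which is nearest for $\Gamma$ is nearest for $\Gamma'$. So by (A) and the last two propositions, $\Gamma$ has (P) whenever the metric is balanced.

Now let $o\in\cK$ and $x\in\cF\cap g.\cF$. Choose $\gamma\in\Gamma$ with $\gamma.x\in\Omega$. Both $\gamma.o$ and $\gamma g.o$ are nearest to $\gamma.x$. So $|g|=d(\gamma.o,\gamma g.o)$ is at most the diameter of the bounded set in (P).
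\end{proof}

\section{Unbalanced metrics}\label{sec:unbalanced}
Unbalanced metrics occur naturally. The Killing metric of real hyperbolic space $\mathbf H^n$ is $2(n-1)$ times the metric of curvature $-1$. So if both factors of $\mathbf H^2\times\mathbf H^3$ have curvature $-1$, the metric is not balanced for $PSL(2,\Z[\sqrt[3]2\,])$.

To prove Theorem~\ref{thm:lattices}(ii) we use the following consequence of finite-sidedness. Let $O=\Gamma.o$, and let $O(y)$ be the finite set of points of $O$ nearest to $y$.

\begin{lemma}\label{lem:chain}
Suppose that $\cF=\cF_S$ with $S$ finite, and put $r=\max\{|s|:s\in S\}$. Let $M\subset X$ be connected, and let $\psi$ be a function on $\bigcup_{y\in M}O(y)$. Suppose that $\psi(p)=\psi(q)$ whenever $y\in M$, $p,q\in O(y)$ and $d(p,q)\le r$. Then $\psi$ is constant.
\end{lemma}
\begin{proof}
Let $y\in M$. If $y'$ is close enough to $y$, every point of $O(y)$ is closer to $y'$ than every point of $O\setminus O(y)$. In particular $O(y')\subset O(y)$, so it suffices to show that $\psi$ is constant on $O(y)$. Choose such a $y'\in X$ for which $O(y')$ is a single point $q$, by moving from $y$ a little way towards a point of $O(y)$. If $p=g.o\in O(y)$ and $p\ne q$, then $y'\notin g.\cF_S$. So for some $s\in S$ the point $gs.o$ is strictly closer to $y'$ than $p$ is. It lies in $O(y)$, and $\psi(gs.o)=\psi(p)$. Repeating this step, we arrive at $q$.
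\end{proof}

Fix a block $I$ for which $\Gamma_I$ is not cocompact and $c_i$ is not constant. It has at least two elements, so (A) applies. Let $\fl_k\oplus\fn_k$ be a Levi decomposition of a proper parabolic $k$-subalgebra of $\fh$. Let $Z\in\fl_k$ be dual, under the Killing form of $\fh$ over $k$, to the functional $W\mapsto\tr_k(\ad W|\fn_k)$ on $\fl_k$. Over $\bar k$, it is the dual of the sum of the roots occurring in $\fn_k$. So $\ad Z$ is diagonalizable with rational eigenvalues, vanishes on $\fl_k$, and has positive eigenvalues on $\fn_k$. Let $E_k\subset\fn_k$ be the eigenspace for the least positive eigenvalue.

Let $Z_i$ be the image of $Z$ in $\fg_i$, and choose $x_1\in X$ with all $Z_i\in\fp_{x_1}$. Put
\[
H=\kappa\sum_{i\in I}c_i^{-1}Z_i,
\]
where $\kappa>0$ makes $H$ a unit vector. Let $\fl$ be the centralizer of $H$ in $\fg$. The sum of the positive eigenspaces of $\ad H$ is $\fn=\fn_k\otimes_\Q\R$. Put $N=\exp\fn$. Since $\fn$ is rational, $\Lambda=\Gamma\cap N$ is cocompact in $N$.

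Let $\lambda$ be the least positive eigenvalue of $\ad H$. Its eigenspace is
\[
E=\bigoplus_{i\in I_0}E_k\otimes_kk_i,
\]
where $I_0$ is the set of $i\in I$ for which $c_i$ is largest. Let $\pi(n)$ be the component of $\log n$ in $E$. Since the eigenvalues on $[\fn,\fn]$ are at least $2\lambda$, the map $\pi:N\to E$ is a surjective homomorphism. The group $\pi(\Lambda)$ contains the projection to $E$ of a $\Z$-lattice in $E_k$. As $I_0\ne I$, strong approximation for the additive group shows that the integers of $k$ are dense in $\prod_{i\in I_0}k_i$. Hence
\begin{equation}\label{eq:dense}
\pi(\Lambda)\ \text{is dense in}\ E.
\end{equation}
This is the only place where we use that the metric is unbalanced.

We recall horospherical coordinates (see \cite[Chapter~2]{Eberlein}). The totally geodesic subspace $Y=\exp(\fl\cap\fp_{x_1}).x_1$ is a Riemannian product $\R\times Y'$, and $\exp(tH)$ translates its first factor by $t$. The map $(n,y)\mapsto n.y$ is a diffeomorphism $N\times Y\to X$. For $\xi\in\fn$, let $\|\xi\|_y$ be the length at $y\in Y$ of the Killing field defined by $\xi$. The eigenspaces of $\ad H$ are orthogonal for this norm, and a path $n(t).y(t)$ has squared speed
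\begin{equation}\label{eq:speed}
|\dot y|^2+\|n^{-1}\dot n\|_y^2.
\end{equation}
In particular the projection $\pr:X\to Y$ does not increase distances. By homogeneity, the norms $\|\cdot\|_y$ and $\|\cdot\|_{y'}$ are uniformly equivalent when $d(y,y')\le1$.

Let $b(x)$ be the $\R$-coordinate of $\pr(x)$, and let $v$ be a rational vector spanning $\bigwedge^{\dim\fn}\fn$. For $W\in\fl\cap\fp_{x_1}$, the inner product of $H$ and $W$ is $\kappa\tr(\ad W|\fn)$. Since $N$ fixes $v$, it follows that $Q_x(v)$ is a constant multiple of $e^{-2b(x)/\kappa}$. A subgroup of finite index in $\Gamma$ keeps $v$ within a $\Z$-lattice. Therefore $b$ attains a maximum on $O$, say at $n_0.y_0$, where $n_0\in N$ and $y_0\in Y$. Normalize $b(y_0)=0$, and write
\[
y_t=\exp(tH).y_0,\qquad\|\xi\|=\|\xi\|_{y_0},\qquad D_T(n)=d(n.y_0,y_T)^2-T^2.
\]
Note that $\|\xi\|_{y_t}=\|e^{-t\ad H}\xi\|$.

\begin{lemma}\label{lem:energy}
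There is a constant $C$ such that, for all $T\ge1$ and $n=\exp\xi\in N$,
\begin{itemize}
\item[(i)] $D_T(n)\le CT\|e^{-T\ad H}\xi\|^2$,
\item[(ii)] if $D_T(n)\le1$, then $Te^{-2\lambda T}\|\pi(n)\|^2\le CD_T(n)$.
\end{itemize}
\end{lemma}
\begin{proof}
For a path $\sigma$ defined on $[0,T]$, the squared distance between its ends is at most $T\int|\dot\sigma|^2$, with equality for a geodesic of constant speed. For (i), take $\sigma(t)=\exp(\phi(t)\xi).y_t$ with $\phi(t)=\min(1,T-t)$. By \eqref{eq:speed} we get $D_T(n)\le T\int_{T-1}^T\|\xi\|_{y_t}^2\,dt$, which gives (i).

For (ii), let $n(t).y(t)$ be the geodesic of constant speed from $n.y_0$ to $y_T$. Put $z(t)=\exp(-tH).y(t)$, a loop in $Y$ based at $y_0$. The product structure of $Y$ gives $\int|\dot y|^2=T+\int|\dot z|^2$, and so
\[
D_T(n)=T\int_0^T|\dot z|^2\,dt+T\int_0^T\|n^{-1}\dot n\|_{y(t)}^2\,dt.
\]
By the Cauchy--Schwarz inequality, $z$ has length at most $1$, so that $d(y(t),y_t)\le1$. Put $f(t)=\pi(n(t))$. Then $\dot f$ is the component of $n^{-1}\dot n$ in $E$, so $e^{-\lambda t}\|\dot f\|\le C'\|n^{-1}\dot n\|_{y(t)}$ for a constant $C'$. Therefore
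\[
\|\pi(n)\|^2\le\int_0^Te^{2\lambda t}\,dt\int_0^Te^{-2\lambda t}\|\dot f\|^2\,dt
\le\frac{e^{2\lambda T}}{2\lambda}\cdot\frac{C'^2D_T(n)}T.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:locate}
Let $\eta>0$. If $T$ is large enough, then for all $n\in N$, every point of $O(n.y_T)$ has the form $n'.y_0$ with $n'\in N$ and $\|\pi(n')-\pi(n)\|<\eta$.
\end{lemma}
\begin{proof}
Put $\delta=\eta/(2C)$ and $w_T=2C\delta^2Te^{-2\lambda T}$. By \eqref{eq:dense}, each $n\in N$ can be written as $\gamma n_0a^{-1}$ with $\gamma\in\Lambda$ and $\|\pi(a)\|<\delta$. This condition on $a$ is open and $\Lambda\backslash N$ is compact, so we can keep $a$ in a bounded set independent of $n$. The point $\gamma n_0.y_0$ of $O$ is at distance $d(a.y_0,y_T)$ from $n.y_T$. The other eigenvalues of $\ad H$ on $\fn$ exceed $\lambda$, so Lemma~\ref{lem:energy}(i) gives $D_T(a)\le w_T$ for large $T$, uniformly in $n$.

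Let $p\in O(n.y_T)$. Since $b(p)\le0$, we have
\[
T^2+d(y_0,\pr p)^2\le d(y_T,\pr p)^2\le d(n.y_T,p)^2\le T^2+w_T.
\]
Now $w_T\to0$. Also $\pr(O)$ has only finitely many points in any bounded set, because $\Lambda$ preserves $O$ and is cocompact in $N$. So $\pr p=y_0$ once $T$ is large, and $p=n'.y_0$ with $D_T(n^{-1}n')\le w_T\le1$. By Lemma~\ref{lem:energy}(ii), $\|\pi(n^{-1}n')\|^2\le2C^2\delta^2<\eta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}(ii)]
Suppose that $\cF=\cF_S$, and let $r$ be as in Lemma~\ref{lem:chain}. Define $\psi$ on $O\cap N.y_0$ by $\psi(n'.y_0)=\pi(n')$. The pairs $p,q\in O\cap N.y_0$ with $d(p,q)\le r$ form finitely many $\Lambda$-orbits, so $\|\psi(p)-\psi(q)\|$ takes finitely many values on them. Choose $\eta>0$ with $2\eta$ smaller than all the nonzero values, and take $T$ as in Lemma~\ref{lem:locate}. Then Lemma~\ref{lem:chain} applies to $M=N.y_T$, and shows that $\psi$ takes a single value on all the sets $O(n.y_T)$. This value is within $\eta$ of $\pi(n)$ for every $n\in N$, which is absurd since $\pi(N)=E\ne0$.
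\end{proof}

\section{An example}\label{sec:selberg}
Let $n\ge3$, and let $X$ be the space of positive definite real symmetric $n\times n$ matrices of determinant $1$, with $SL(n,\R)$ acting by $g.x=gxg^t$. The \emph{Dirichlet--Selberg domain} of a discrete subgroup is defined like $\cF$, but with the distance from an orbit point $p$ to $y$ replaced by
\[
\fs(p,y)=\tr(p^{-1}y).
\]
Its sides lie in hyperplanes. For $SL(n,\Z)$ it is finite-sided, by Venkov's reduction theory \cite{Venkov}; see Looijenga \cite{Looijenga} for a general theory of such linear domains in rational cones.

Let a bar denote the nontrivial automorphism of $\Q(\sqrt2)$, and let $J$ be the matrix with $1$'s on the antidiagonal and $0$'s elsewhere. Put
\[
\Gamma=\{g\in SL(n,\Z[\sqrt2\,]):\bar g^tJg=J\}.
\]
This is the group of integer points of a special unitary $\Q$-group whose group of real points is $SL(n,\R)$, so it is a lattice in $SL(n,\R)$ \cite[Chapter~6]{Morris}. With $E_{ij}$ the matrix units, it contains the unipotent elements
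\begin{equation}\label{eq:unipotents}
\exp(aE_{12}-\bar aE_{n-1,n}),\qquad a\in2\Z[\sqrt2\,],
\end{equation}
and so is not cocompact. Its Riemannian Dirichlet domains are finite-sided, by Theorem~\ref{thm:lattices}(i) and Proposition~\ref{prop:converse}.

\begin{proposition}\label{prop:selberg}
For no base point $o$ is the Dirichlet--Selberg domain of $\Gamma$ cut out by finitely many of its defining inequalities.
\end{proposition}
\begin{proof}
Suppose that it is. Let $O=\Gamma.o$, and now let $O(y)$ be the set of $p\in O$ minimizing $\fs(p,y)$. Lemma~\ref{lem:chain} holds in this setting with the same proof, where $y'$ is chosen off the finitely many hyperplanes $\fs(p,\cdot)=\fs(q,\cdot)$ given by distinct $p,q\in O(y)$. Let $r$ be the number in that lemma.

Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$, and let $U$ be spanned by $e_1,\ldots,e_{n-1}$. Let $\rho(p)$ be the restriction to $U$ of the quadratic form with matrix $p^{-1}$. The stabilizer $\Gamma'$ in $\Gamma$ of the line $\R e_1$ preserves $U$, and $\rho$ is $\Gamma'$-equivariant.

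\emph{Claim. If $\rho$ is bounded on $O'\subset O$, then $\det\rho$ is bounded away from $0$ on $O'$, and $O'$ lies in finitely many $\Gamma'$-orbits.}

Let $p=g.o$ and $w=g^{-1}e_1\in\Z[\sqrt2\,]^n$. The coordinates of $g^{-1}(e_1\wedge\cdots\wedge e_{n-1})$ are, up to sign, the entries of the last row of $g$. Since $g=J(\bar g^{-1})^tJ$, these are the entries of $\bar w$. So $\rho(p)(e_1)\det\rho(p)$ lies between two fixed positive multiples of $|w|^2|\bar w|^2$. Now $|w||\bar w|\ge1$, which gives the first assertion. Also $|w||\bar w|$ is bounded for $p\in O'$. After multiplying $w$ by a unit of $\Z[\sqrt2\,]$, both $w$ and $\bar w$ are bounded. So there are finitely many possibilities for the line $\R w$, and hence for the coset $\Gamma'g$. This proves the claim.

Let $\cC$ be the closure of $\rho(O)$ in the vector space of quadratic forms on $U$. By the claim, its elements are positive definite. The elements \eqref{eq:unipotents} lie in $\Gamma'$ and act on $U$ as $u_a=1+aE_{12}$. Since these $a$ are dense in $\R$, the set $\cC$ is invariant under $u_t$ for all real $t$.

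For a positive definite symmetric tensor $\sigma$ on $U$, let $\mu(\sigma)=\min\{\langle q,\sigma\rangle:q\in\cC\}$. The function $\mu$ is concave, and every minimizing $q$ is a supergradient of it at $\sigma$. Fix a $\sigma$ at which $\mu$ is differentiable, so that there is a unique minimizer $q_0$. For $0\le t\le1$ and $\delta>0$, let $y_{t,\delta}\in X$ be the positive multiple of $u_t\sigma+\delta o$ with determinant $1$. Here $u_t\sigma$ is regarded as a symmetric tensor on $\R^n$. Each $p\in O(y_{t,\delta})$ minimizes
\[
\langle\rho(p),u_t\sigma\rangle+\delta\,\fs(p,o).
\]
For each $t$, the infimum of the first term over $O$ is $\mu(\sigma)$. By compactness of $[0,1]$, finitely many points of $O$ suffice to approach it, to any given accuracy, for all $t$. So as $\delta\to0$ we have $\langle\rho(p),u_t\sigma\rangle\to\mu(\sigma)$, and therefore $u_{-t}\rho(p)\to q_0$, uniformly for $0\le t\le1$ and $p\in O(y_{t,\delta})$.

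Let $d_U$ be a $GL(U)$-invariant Riemannian distance on the positive definite forms on $U$. Let $O'$ be the set of $p\in O$ with $d_U(\rho(p),u_tq_0)\le1$ for some $t\in[0,1]$. By the claim, $d_U(\rho(p),\rho(p'))$ takes finitely many values on the pairs $p,p'\in O'$ with $d(p,p')\le r$. Also $u_1q_0\ne q_0$, since $u_1$ is a nontrivial unipotent. Choose $0<\eta<1$ with $2\eta$ smaller than $d_U(q_0,u_1q_0)$ and than all the nonzero values just mentioned. Choose $\delta$ so that $d_U(\rho(p),u_tq_0)<\eta$ for all $t$ and all $p\in O(y_{t,\delta})$. Then Lemma~\ref{lem:chain} applies with $M=\{y_{t,\delta}:0\le t\le1\}$ and $\psi=\rho$. So a single form is within $\eta$ of both $q_0$ and $u_1q_0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.
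\bibitem{Borel} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem{BNST} L. Borisov, P. Neff, S. Sra and C. Thiel, \emph{The sum of squared logarithms inequality in arbitrary dimensions}, Linear Algebra Appl. \textbf{528} (2017), 124--146.
\bibitem{CS} D. I. Cartwright and T. Steger, \emph{Finding generators and relations for groups acting on the hyperbolic ball}, arXiv:1701.02452.
\bibitem{Corlette} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.
\bibitem{DR} C. Davalo and J. M. Riestenberg, \emph{Dirichlet domains for Anosov subgroups}, arXiv:2402.06408.
\bibitem{Du} Y. Du, \emph{Busemann--Selberg functions and completeness for Dirichlet--Selberg domains in $SL(n,\R)/SO(n,\R)$}, arXiv:2412.06987.
\bibitem{Eberlein} P. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.
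\bibitem{EP} D. B. A. Epstein and C. Petronio, \emph{An exposition of Poincar\'e's polyhedron theorem}, Enseign. Math. \textbf{40} (1994), 113--170.
\bibitem{GR} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. \textbf{92} (1970), 279--326.
\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.
\bibitem{Kapovich} M. Kapovich, \emph{Geometric algorithms for discreteness and faithfulness}, in: Computational aspects of discrete subgroups of Lie groups, Contemp. Math. \textbf{783}, Amer. Math. Soc., 2023.
\bibitem{Looijenga} E. Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014), 1939--1962.
\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
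\bibitem{Morris} D. W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015; arXiv:math/0106063.
\bibitem{Ratcliffe} J. G. Ratcliffe, \emph{Foundations of hyperbolic manifolds}, 3rd ed., Springer, 2019.
\bibitem{Riley} R. Riley, \emph{Applications of a computer implementation of Poincar\'e's theorem on fundamental polyhedra}, Math. Comp. \textbf{40} (1983), 607--632.
\bibitem{Sra} S. Sra, \emph{Logarithmic inequalities under an elementary symmetric polynomial dominance order}, arXiv:1509.05902.
\bibitem{Venkov} B. A. Venkov, \emph{On the reduction of positive quadratic forms} (Russian), Izv. Akad. Nauk SSSR Ser. Mat. \textbf{4} (1940), 37--52.
\end{thebibliography}

\end{document}
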